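\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{oftp}{Organization of this paper}
\newtheorem*{nota}{Notations}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
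\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\red}{\mathrm{red}}
\newcommand{\der}{\mathrm{der}}

\title[Stable reduction of PEL Shimura varieties]{On the stable reduction of PEL Shimura varieties with Iwahori level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 14G35, 14B05}
\keywords{Shimura varieties, local models, stable reduction, log canonical singularities}

\begin{document}
\maketitle

\begin{abstract}
We study the Rapoport--Zink integral models of Shimura varieties of PEL type A and C, at an odd prime which is at most tamely ramified, with the level given by an alcove. For a compact Shimura variety, we prove that this model is the stable model in the sense of Koll\'ar, Shepherd-Barron and Alexeev. More precisely, its canonical divisor is $\Q$-Cartier and ample, and it forms a log canonical pair with its special fiber after every base change. In particular, the model is determined by its generic fiber as an abstract variety. We also obtain stable reduction at pro-$p$ Iwahori level after a tame base change.
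\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the stable reduction problem for Shimura varieties. A smooth projective variety with ample canonical bundle over a $p$-adic field has at most one \emph{stable model}, the higher-dimensional analogue of the Deligne--Mumford model of a curve. There is no general existence theorem for such models in mixed characteristic. We solve the problem for compact Shimura varieties of PEL type A and C with Iwahori and pro-$p$ Iwahori level, in all dimensions.

Let us first recall the notions involved. Let $O$ be a $p$-adic discrete valuation ring with algebraically closed residue field $k$. A flat $O$-scheme $X$ with smooth generic fiber and reduced special fiber is \emph{locally stable} if $K_X$ is $\Q$-Cartier and the pair $(X,X_k)$ is log canonical after every finite extension of $O$. It is \emph{stable} if, in addition, it is proper and $K_X$ is ample. See Definition \ref{stdf}, and \cite{Ko23} for the theory in characteristic zero. On the other hand, Rapoport and Zink \cite{RZ} defined integral models of PEL Shimura varieties with parahoric level as moduli spaces of chains of abelian varieties. Characterizing integral models without reference to their construction is a long-standing problem; see \cite{Pa18}. We identify the two kinds of models.

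We review earlier work in three directions. First, some of these models are semi-stable. The basic case is the theorem of Deligne and Rapoport \cite{DR} on $X_0(p)$; they also treat $X_1(p)$ after a tame base change. The unitary case of signature $(1,n-1)$ at a split prime is similar \cite{RZ,HRa}. However, the classification of He, Pappas and Rapoport \cite{HPR} shows that semi-stability is rare. Resolutions were constructed in some further cases by Genestier \cite{Ge} and Faltings \cite{Fa}.

Second, the singularities have been studied through local models. Their special fibers are reduced unions of affine Schubert varieties by G\"ortz \cite{Go} and Pappas and Zhu \cite{PZ}. They are Cohen--Macaulay by Haines and Richarz \cite{HRi}; see also \cite{FHLR}. These properties do not imply log canonicity. Models with pro-$p$ Iwahori level were recently studied by Marazza \cite{Ma} and by Pappas and Rapoport \cite{PR26}.

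Third, there are characterizations of integral models. At hyperspecial level, Milne \cite{Mi} uses an extension property of the whole prime-to-$p$ tower. At parahoric level, Pappas \cite{Pa23} and Pappas and Rapoport \cite{PR24} use in addition a display or a shtuka on the model. To our knowledge, it was not known in general that a singular model is determined by the single variety which is its generic fiber.

\subsection{Main results}

Let $(B,*,V,\psi,h)$ be a PEL datum of type A or C, where $B$ is a simple $\Q$-algebra with center $L$. Let $L^+$ be the fixed field of $*$ in $L$, and $G$ the associated similitude group. We assume the following:
\begin{itemize}
\item $p$ is odd and at most tamely ramified in $L$,
\item $O_B$ is a $*$-stable order of $B$ which is maximal at $p$.
\end{itemize}
The signatures are arbitrary, and $G_{\Qp}$ need not be quasi-split. In Section \ref{rzmd} we attach a self-dual multichain of lattices $\cL$ to an interior point of an alcove. Its stabilizer $K_p\subset G(\Qp)$ is an Iwahori subgroup if $L/L^+$ is unramified above $p$, for example in type C. In general, $K_p$ contains an Iwahori subgroup with index a power of $2$.

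Put $K=K_pK^p$ with $K^p$ sufficiently small. Let $E$ be the completed maximal unramified extension of the completion of the reflex field at a place above $p$. We write $\Sh_K$ for the Shimura variety over $E$, and $\sS_K$ for its closure in the Rapoport--Zink moduli scheme for $\cL$ over $O_E$.

\begin{thm}[Theorem \ref{glst}]\label{mth1}\leavevmode
\begin{enumerate}
\item The scheme $\sS_K$ is locally stable, and its special fiber is semi-log canonical.
\item The canonical divisor of $\sS_K$ is ample on the special fiber.
\item If $\Sh_K$ is proper, then $\sS_K$ is the stable model of $\Sh_K$.
\end{enumerate}
\end{thm}

Combining this with Lemma \ref{uniq}, we obtain an intrinsic description of $\sS_K$.

\begin{cor}\label{mcor}
Suppose that $\Sh_K$ is proper. Let $R_m$ be the module of $m$-canonical forms on $\Sh_K$ which extend to a section of $m(K_Z+Z_{k,\red}-Z_k)$ on every proper normal model $Z$ of $\Sh_K$ over $O_E$. Then
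\[
\sS_K=\Proj\bigoplus_{m\geq0}R_m .
\]
In particular, every $E$-isomorphism between two such Shimura varieties extends to their integral models.
\end{cor}

Let $K_p^+$ be the pro-$p$ Iwahori subgroup contained in $K_p$.

\begin{thm}[Theorem \ref{glg1}]\label{mth2}
Suppose that $\Sh_K$ is proper. Let $K_p^+\subset K'_p\subset K_p$, and let $E'/E$ be a finite extension whose degree is divisible by $[K_p:K_p^+]$, which is prime to $p$. Then the normalization of $\sS_K\otimes O_{E'}$ in $\Sh_{K'_pK^p}\otimes E'$ is a stable model.
\end{thm}

\subsection{Results on the local models}\label{lcrs}

Our local results do not require a PEL datum. Let $p$ be odd, $F$ the completion of the maximal unramified extension of $\Qp$, $G$ a connected reductive group over $F$, and $\{\mu\}$ a conjugacy class of minuscule geometric cocharacters with reflex field $E/F$. We assume the following:
\begin{itemize}
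\item $G$ splits over a tamely ramified extension, and $p\nmid\#\pi_1(G^{\der})$,
\item there is a representation $V$ of $G$ over $F$ on which $\mu$ has weights $0$ and $1$, and whose trace form on $\Lie G^{\der}$ is $c$ times the Killing form for some $c\in\Q_{>0}$.
\end{itemize}
Let $\cI$ be an Iwahori group scheme of $G$, and $M$ the Pappas--Zhu local model of $(\cI,\mu)$ over $O_E$.

\begin{thm}[Theorem \ref{lcst}, Corollary \ref{para}]\leavevmode
\begin{enumerate}
\item The scheme $M$ is locally stable, and its special fiber is semi-log canonical.
\item The local model for an arbitrary parahoric subgroup of $G$ is locally stable if and only if it is $\Q$-Gorenstein.
\end{enumerate}
\end{thm}

Here is an outline of the proofs. A rational point $x$ of the alcove gives a graded lattice chain in $V$, hence a $\Q$-line bundle on $M$. Suitably scaled, it differs from $-K_M$ by a divisor supported on the special fiber. We compute this divisor along the sections of $M$ fixed by a maximal torus. It is governed by the differential at $x$ of a convex quadratic function, and we show that this function attains its minimum at an \emph{interior} point $x_0$ of the alcove.

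This has three consequences. Taking $x=x_0$, we see that $K_M$ is $\Q$-Cartier. The same formula expresses the canonical divisor of $\sS_K$ as a positive combination of Hodge bundles. Finally, varying $x$ near $x_0$ gives enough $\Q$-Cartier divisors to isolate any one component of the special fiber. We can then apply the inversion of adjunction of Ma, Schwede, Tucker, Waldron and Witaszek \cite{MSTWW} to that component, using the Frobenius splitting of Schubert varieties. No resolution of singularities is needed.

\begin{rem}
The divisors on the special fiber which appear in this way are, up to scaling, those of the divisor theorem of Pappas and Rapoport \cite{PR26}. We need only their $\Q$-Cartier property, which we recover along the way. Our formula for $K_M$ is a mixed characteristic counterpart of Ramanathan's formula \cite{Ra} for the canonical divisor of a Schubert variety.
\end{rem}

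\begin{rem}
We do not prove stable reduction for other parahoric levels, or for levels deeper than $K_p^+$. We also do not treat compactifications of non-compact Shimura varieties.
\end{rem}

\begin{oftp}
Section \ref{stmd} contains generalities on stable models and a criterion for local stability. Section \ref{alcv} computes volumes of lattices and constructs the point $x_0$. Section \ref{sglm} determines the canonical divisor of $M$ and proves the local results. Section \ref{glob} applies them to Shimura varieties.
\end{oftp}

\begin{nota}\leavevmode
\begin{itemize}
\item \textbf{Fields.} We write $k=\overline{\mathbb{F}}_p$ for the residue field of $F$, and $v$ for the valuation on $\Fb$ with $v(p)=1$. The letters $O,O'$ denote rings of integers of finite extensions of $F$.
\item \textbf{Divisors.} For a normal $O$-scheme $X$, flat and of finite type, $K_X$ denotes a Weil divisor of the relative dualizing sheaf. We write line bundles additively when convenient.
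\end{itemize}
\end{nota}

\section{Stable models}\label{stmd}

\subsection{Definition and uniqueness}

By a \emph{model} over $O$ we mean a normal, flat, separated $O$-scheme of finite type with smooth generic fiber. If the special fiber of a model $X$ is reduced, then $X_{O'}$ is again a model for every $O'\supset O$, by Serre's criterion.

\begin{dfn}\label{stdf}
Let $X$ be a model with reduced special fiber such that $K_X$ is $\Q$-Cartier.
\begin{enumerate}
\item The pair $(X,X_k)$ is \emph{log canonical} if
\[
K_Z+Z_{k,\red}-f^*(K_X+X_k)\geq0
\]
for every proper birational morphism $f\colon Z\to X$ with $Z$ normal.
\item The model $X$ is \emph{locally stable} if $(X_{O'},X_k)$ is log canonical for every $O'\supset O$.
\item The model $X$ is \emph{stable} if it is locally stable and proper, and $K_X$ is ample.
\end{enumerate}
\end{dfn}

The inequality in (i) is automatic along horizontal divisors because the generic fiber is smooth. So (i) agrees with the usual notion. For a prime divisor $D\subset Z_k$, we write $a(D)$ for its coefficient in the left-hand side. It depends only on the valuation defined by $D$.

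\begin{lem}\label{uniq}
Let $X$ be a proper locally stable model, and let $mK_X$ be Cartier with $m>0$. Then $H^0(X,mK_X)$ consists of those $m$-canonical forms on the generic fiber which extend to a section of $m(K_Z+Z_{k,\red}-Z_k)$ on every proper model $Z$ of that fiber. In particular, a variety has at most one stable model.
\end{lem}

\begin{proof}
One inclusion follows by taking $Z=X$. For the other, choose a proper model $Z'$ dominating both $X$ and $Z$. By log canonicity, a section of $mK_X$ pulls back to a section of $m(K_{Z'}+Z'_{k,\red}-Z'_k)$. We then push it forward to $Z$. The last assertion holds since a stable model is the $\Proj$ of its canonical ring.
\end{proof}

\subsection{Tame covers}

\begin{lem}\label{tame}
Let $X$ be a locally stable model over $O$. Consider a finite \'etale cover of its generic fiber which is a quotient of a torsor under a finite group of order $n$ prime to $p$. Let $O'/O$ have degree divisible by $n$, and let $Y$ be the normalization of $X_{O'}$ in the base change of this cover. Then $Y$ is locally stable. It is stable if $X$ is.
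\end{lem}

\begin{proof}
Since $X_k$ is reduced, Abhyankar's lemma shows that the finite morphism $g\colon Y\to X_{O'}$ is \'etale at the generic points of $Y_k$. Hence $K_Y=g^*K_{X_{O'}}$. Moreover, $Y_k$ is a generically reduced Cartier divisor on a normal scheme, so it is reduced. Thus the formation of $Y$ commutes with further extensions of $O'$, and it suffices to prove that $(Y,Y_k)$ is log canonical.

Let $D'$ be a vertical prime divisor over $Y$. The restriction of its valuation is the valuation of a vertical prime divisor $D$ over $X_{O'}$ (see \cite[2.22, 2.42]{Ko13}). Let $e$ be the ramification index and $\mathfrak d$ the exponent of the different. Then $\mathfrak d\geq e-1$, and the Hurwitz formula gives
\[
a(D')=e\,a(D)+\mathfrak d-(e-1)\geq0 .
\]
The last assertion follows from the finiteness of $g$.
\end{proof}

\subsection{A criterion for local stability}

We use the following form of inversion of adjunction.

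\begin{thm}[\cite{MSTWW}]\label{inva}
Let $R$ be a complete normal local domain, $S$ a normal prime divisor on $\operatorname{Spec}R$ which is $F$-finite of characteristic $p$, and $\Delta\geq0$ a $\Q$-divisor not containing $S$ such that $K_R+S+\Delta$ is $\Q$-Cartier. If $(S,\Diff_S(\Delta))$ is strongly $F$-regular, then $(\operatorname{Spec}R,S+\Delta)$ is purely log terminal.
\end{thm}

In \cite{MSTWW}, the hypothesis is that $(S,\Diff_S(\Delta))$ is BCM-regular. This follows from strong $F$-regularity by \cite{MS}.

\begin{prop}\label{crit}
Let $X$ be a model with reduced special fiber which satisfies the following:
\begin{itemize}
\item[(a)] $K_X$ is $\Q$-Cartier,
\item[(b)] the irreducible components of $X_k$ are normal, and each point of codimension one of $X_k$ is a regular point or a node,
\item[(c)] for each component $S$, with $B_S\subset S$ the reduced divisor of nodes, the pair $(S,tB_S)$ is strongly $F$-regular for all rational $0\leq t<1$,
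\item[(d)] for each component $S$, there is an effective $\Q$-Cartier divisor $D_S$ on $X$ whose support is the union of the other components.
\end{itemize}
Let $X'$ be a model such that the complete local ring at each closed point of $X'_k$ is $O$-isomorphic to one of $X$. Then $X'$ is locally stable. If $X$ is Cohen--Macaulay, then $X'_k$ is semi-log canonical.
\end{prop}

\begin{proof}
The hypotheses are preserved by extension of $O$. Reducedness and the $\Q$-Cartier property can be checked on completions. Log canonicity also descends from completions, because the completion maps are regular and hence preserve normality and discrepancies. So it suffices to show that $(X,X_k)$ is log canonical after completion at a closed point $z\in X_k$.

Choose a component $S$ containing $z$, and put $\Delta_\epsilon=X_k-S-\epsilon D_S$. This divisor is effective for small rational $\epsilon\geq0$, and $K_X+S+\Delta_\epsilon$ is $\Q$-Cartier. By (b), the Cartier divisor $X_k$ is Gorenstein at its points of codimension one, and so $X$ is Gorenstein at these points. Adjunction from $X$ to $X_k$ and then to $S$ gives $\Diff_S(\Delta_0)=B_S$. Therefore
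\[
\Diff_S(\Delta_\epsilon)=B_S-\epsilon D_S|_S .
\]
The support of $D_S|_S$ is exactly $B_S$. Hence, for small $\epsilon>0$, the right-hand side lies between $0$ and $tB_S$ for some $t<1$. By (c) and Theorem \ref{inva}, the completion of $(X,X_k-\epsilon D_S)$ at $z$ is purely log terminal. Letting $\epsilon\to0$ in each discrepancy, we obtain log canonicity.

Strongly $F$-regular pairs are Kawamata log terminal by \cite[Theorem 3.3]{HW}. So the same limit shows that the completions of $(S,B_S)$ are log canonical. If $X$ is Cohen--Macaulay, then $X'_k$ is $S_2$, nodal in codimension one and $\Q$-Gorenstein. Hence it is semi-log canonical.
\end{proof}

\section{A distinguished point of the alcove}\label{alcv}

Until the end of Section \ref{sglm}, we work in the setting of Section \ref{lcrs}. Let $\Ft/F$ be a finite tame Galois extension splitting $G$, and put $\Gamma=\Gal(\Ft/F)$. Let $A$ be a maximal $F$-split torus. Since $G$ is quasi-split, its centralizer $T$ is a maximal torus. We write $\Phi$ for the set of absolute roots and $W_0$ for the relative Weyl group. The actions of $W_0$ and $\Gamma$ on $X^*(T)$ commute. We choose $A$ so that its apartment $\cA$ in the reduced building contains the open alcove $\fa$ of $\cI$.

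\subsection{Norms}

A \emph{norm} on a finite-dimensional vector space $U$ over one of our valued fields is a function of the form
\[
\nu\Bigl(\sum a_iu_i\Bigr)=\min_i\,(v(a_i)+c_i),\qquad c_i\in\Q,
\]
for some basis $(u_i)$, which is then called orthogonal. We put $U_r=\{u\in U\mid\nu(u)\geq r\}$. Norms pass to subspaces, quotients, duals, exterior powers and extensions of scalars. We use \emph{tame descent}: a Galois-invariant norm over a finite tame Galois extension is the base change of its restriction to the ground field (\cite{Pr}, applied to $\GL(U)$).

A Chevalley basis of $\fg=\Lie G$ over $\Ft$ defines a point $o$ of the apartment of $T_{\Ft}$ and a split reductive model of $G_{\Ft}$. Let $G_o\subset G(\Fb)$ be the group of integral points of this model, and $\nu_o$ the norm on $\fg_{\Fb}$ defined by its Lie algebra. We call $x\in\cA$ \emph{rational} if $\alpha(x-o)\in\Q$ for all $\alpha\in\Phi$. In this case we choose $t\in(T\cap G^{\der})(\Fb)$ with $v(\alpha(t))=-\alpha(x-o)$ for all $\alpha$, and put
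\[
G_x=tG_ot^{-1},\qquad \nu_x=\nu_o\circ\operatorname{Ad}(t)^{-1}.
\]
Then $G_x$ is the stabilizer of $x$ in the extended building, and $\nu_x$ is the Moy--Prasad norm. Both depend only on $x$, and they are Galois-invariant. The group $G_x$ acts transitively on the $\Fb$-points of every flag variety of $G$, since $G_o$ does. For $x\in\fa$, we have $\cI(O_F)\subset G_x$, and tameness gives
\[
\Lie\cI=\{Y\in\fg\mid\nu_x(Y)\geq0\}.
\]

We say that a norm on $V$ is \emph{$G_x$-invariant} if its base change to $\Fb$ is. The decomposition into weight spaces for $T$ is orthogonal for such a norm, because $G_x$ contains the integral points of $T_{\Fb}$.

\begin{lem}\label{exno}
For every rational $x\in\cA$, there is a $G_x$-invariant norm on $V$.
\end{lem}

\begin{proof}
Take a lattice in $V_{\Ft}$ stable under the split model attached to $o$. Shifting its norm by $-v(\chi(t))$ on the $\chi$-weight space, we obtain a $G_x$-invariant norm on $V_{\Ft}$. The minimum of its $\Gamma$-conjugates is invariant under both $G_x$ and $\Gamma$. It descends to $V$.
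\end{proof}

\subsection{Volumes of lattices}

For a lattice $N$ with basis $l_1,\dots,l_m$ in a space with norm $\nu$, put $\vol_\nu(N)=\nu(l_1\wedge\dots\wedge l_m)$.

Let $U$ be a representation of $T$ over $F$, with a norm $\nu$ for which the weight decomposition of $U_{\Ft}$ is orthogonal. Apply tame descent to one weight space in each $\Gamma$-orbit and to the stabilizer of its weight. We obtain an orthogonal basis of $U_{\Ft}$ which consists of weight vectors and is permuted by $\Gamma$, such that each vector has the same stabilizer as its weight. Let $u_j$ be representatives of the orbits of this basis, $\chi_j$ their weights, and $n_j=\#(\Gamma\chi_j)$.

\begin{lem}\label{volu}
Let $\Sigma$ be a set of weights, $U^\Sigma$ the sum of the corresponding weight spaces in $U_{\Ft}$, and $U_r^\Sigma$ the image of $U_r\otimes O_{\Ft}$ under the projection to $U^\Sigma$. Put $m_j=\#(\Gamma\chi_j\cap\Sigma)$, and let $r_j$ be the least element of $\nu(u_j)+\frac1{n_j}\Z$ which is $\geq r$. Then
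\[
\vol_\nu(U_r^\Sigma)=\sum_jm_j\Bigl(r_j-\frac1{2n_j}\Bigr)+Q_U(\Sigma),\qquad Q_U(\Sigma):=\sum_j\frac{m_j^2}{2n_j}.
\]
\end{lem}

\begin{proof}
Let $F_j$ be the field of definition of $\chi_j$. It is totally ramified of degree $n_j$ over $F$; let $\pi_j$ be a uniformizer. After multiplying $u_j$ by a power of $\pi_j$, we may assume $\nu(u_j)=r_j$. Then $U_r$ is the direct sum over $j$ of the modules
\[
\Bigl\{\sum_\gamma\gamma(au_j)\Bigm| a\in O_{F_j}\Bigr\},
\]
where $\gamma$ runs over the $F$-embeddings of $F_j$. We have $O_{F_j}=O_F[\pi_j]$. Hence the image of the $j$-th summand has the basis
\[
\sum_{\gamma\chi_j\in\Sigma}\gamma(\pi_j)^i\,\gamma(u_j),\qquad 0\leq i<m_j .
\]
By tameness, the difference of two distinct conjugates of $\pi_j$ has valuation $1/n_j$. The Vandermonde determinant now shows that this summand has volume $m_jr_j+m_j(m_j-1)/2n_j$.
\end{proof}

\subsection{The point $x_0$}

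For $\alpha\in\Phi$, put $n_\alpha=\#(\Gamma\alpha)$, and choose a root vector $u_\alpha$ over the field of definition of $\alpha$. The function $x\mapsto\nu_x(u_\alpha)$ extends to an affine function on $\cA$ with linear part $\alpha$. The walls of $\cA$ are the hyperplanes on which one of these functions takes a value in $\frac1{n_\alpha}\Z$.

For an alcove $\fb$, let $r_{\alpha,\fb}$ be the translate of this function by an element of $\frac1{n_\alpha}\Z$ which satisfies $0<r_{\alpha,\fb}<1/n_\alpha$ on $\fb$. The bracket $[u_\alpha,u_{-\alpha}]$ is a multiple of the coroot by an element of the field of definition of $\alpha$. Hence $r_{\alpha,\fb}+r_{-\alpha,\fb}=1/n_\alpha$. Put
\[
s_{\alpha,\fb}=r_{\alpha,\fb}-\frac1{2n_\alpha},\qquad
\varphi_\fb=\frac14\sum_{\alpha\in\Phi}s_{\alpha,\fb}^2,\qquad
\delta_\fb(x)=\frac12\sum_{\alpha\in\Phi}s_{\alpha,\fb}(x)\,\alpha .
\]
Then $s_{-\alpha,\fb}=-s_{\alpha,\fb}$. The function $\varphi_\fb$ is a strictly convex quadratic function on $\cA$, and $\delta_\fb$ is its differential. Thus $\delta:=\delta_\fa$ is an affine isomorphism from $\cA$ to $(\mathbb{R}\Phi)^\Gamma$, which identifies the rational points with $(\Q\Phi)^\Gamma$.

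\begin{dfn}
We denote by $x_0\in\cA$ the unique point with $\delta(x_0)=0$.
\end{dfn}

\begin{prop}\label{intr}
The point $x_0$ lies in the open alcove $\fa$.
\end{prop}

\begin{proof}
The point $x_0$ is the unique minimum of $\varphi_\fa$. On the closure $\overline\fb$ of any alcove, we have $|s_{\alpha,\fb}|\leq1/2n_\alpha$ and $s_{\alpha,\fa}-s_{\alpha,\fb}\in\frac1{n_\alpha}\Z$. Hence $\varphi_\fb\leq\varphi_\fa$ on $\overline\fb$. Moreover, $\varphi_{w\fa}\circ w=\varphi_\fa$ for every $w$ in the affine Weyl group, as $w$ is represented in $G(F)$.

Choose $w$ with $x_0\in w\overline\fa$. Then
\[
\varphi_\fa(w^{-1}x_0)=\varphi_{w\fa}(x_0)\leq\varphi_\fa(x_0),
\]
and so $x_0=w^{-1}x_0\in\overline\fa$.

Suppose that $x_0$ lies on a wall $H$ of $\fa$, and let $w$ be the reflection in $H$. Then $x_0$ also minimizes $\varphi_{w\fa}$, so that $\delta_{w\fa}(x_0)=\delta_\fa(x_0)=0$. On the other hand, $H$ is the only wall separating $\fa$ from $w\fa$. Hence $s_{\alpha,w\fa}-s_{\alpha,\fa}$ equals $\pm1/n_\alpha$ if $r_{\pm\alpha,\fa}$ vanishes on $H$, and equals $0$ otherwise. It follows that
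\[
\delta_{w\fa}-\delta_\fa=\sum_{r_{\alpha,\fa}|_H=0}\frac{\alpha}{n_\alpha}.
\]
This sum is non-empty, and each term is positive on a normal vector of $H$ pointing into $\fa$. This is a contradiction.
\end{proof}

\section{Singularities of the local models}\label{sglm}

The goal of this section is the following theorem.

\begin{thm}\label{lcst}
The local model $M$ is Cohen--Macaulay and satisfies conditions \textup{(a)--(d)} of Proposition \ref{crit}. In particular, $M$ is locally stable and $M_k$ is semi-log canonical.
\end{thm}

\subsection{Preliminaries}

Choose $\mu\in X_*(T)$ dominant for a Borel subgroup defined over $F$. For $\lambda\in\{\mu\}$, let $P_\lambda$ be the parabolic subgroup whose Lie algebra is the sum of the weight spaces of $\lambda$ of weight $\leq0$. Let $X_\mu$ be the variety of these parabolic subgroups, and $e_\lambda$ the point $P_\lambda$. The weight $0$ subspace of $\lambda$ in $V$ is stable under $P_\lambda$. The quotients by these subspaces form a $G$-equivariant quotient bundle $\cQ$ of $V\otimes\cO_{X_\mu}$.

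We use the following known properties of $M$.
\begin{itemize}
\item[(M1)] The scheme $M$ is a projective model of $X_\mu$ with an action of $\cI$. Its special fiber is reduced, and is a union of Schubert varieties in the affine flag variety of a tame group over $k((u))$ with the same Iwahori--Weyl group and apartment as $G$. The orbits of $\cI_k$ are the Schubert cells \cite[\S\S8--9]{PZ}.
\item[(M2)] The irreducible components of $M_k$ are the Schubert varieties $S_\lambda$ of the translations $t_\lambda$ attached to $\lambda\in W_0\mu$. The point $e_\lambda$ specializes to the point $t_\lambda$ of the open cell of $S_\lambda$ \cite[\S9]{PZ}.
\item[(M3)] The Schubert varieties are normal. Each has a Frobenius splitting which is compatible with all its Schubert subvarieties \cite[Theorem 8.4]{PR08}, \cite[Theorem 4.1]{FHLR}.
\item[(M4)] The scheme $M$ is Cohen--Macaulay \cite{HRi}.
\item[(M5)] Local models are functorial in the pair consisting of the parahoric group scheme and $\mu$ \cite{AGLR}. In particular, if $\Lambda\subset V$ is an $\cI(O_F)$-stable lattice, then $\cQ$ extends to a quotient bundle $\cQ_\Lambda$ of $\Lambda\otimes\cO_M$.
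\end{itemize}

Let $\lambda^\natural$ be the $\Gamma$-average of the image of $\lambda$ in the adjoint group. Up to a sign convention, $t_\lambda$ acts on $\cA$ as the translation by $\lambda^\natural$. For $\lambda\in W_0\mu$, the vectors $\lambda^\natural$ lie on a sphere for a $W_0$-invariant rational inner product. They are pairwise distinct. Indeed, the stabilizer of $\mu^\natural$ in the absolute Weyl group is generated by simple reflections, and a simple root orthogonal to $\mu^\natural$ is orthogonal to $\mu$.

\subsection{The canonical divisor}

Let $x\in\fa$ be rational, and $\nu$ a $G_x$-invariant norm on $V$. The lattices $V_r$ are stable under $\cI(O_F)$. We define
\[
\cN_\nu=\int_0^1\det\cQ_{V_r}\,dr\in\Pic(M)\otimes\Q .
\]
This is a finite sum with positive rational coefficients. Its generic fiber is $\det\cQ$.

\begin{prop}\label{cano}
On $\widetilde M=M\otimes O_{\Ft}$, we have a $\Q$-linear equivalence of Weil divisors
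\[
-K_{\widetilde M}\sim_\Q\frac1{2c}\,\cN_\nu-[\Ft:F]\sum_{\lambda\in W_0\mu}\langle\delta(x),\lambda\rangle S_\lambda .
\]
\end{prop}

\begin{proof}
For $\lambda\in W_0\mu$, put $\Sigma_\lambda=\{\chi\in X^*(T)\mid\langle\chi,\lambda\rangle=1\}$. The fibers at $e_\lambda$ of the tangent bundle and of $\cQ$ are $\fg^{\Sigma_\lambda}$ and $V^{\Sigma_\lambda}$ respectively.

\emph{Step 1: the generic fiber.} The torus $T$ acts on the determinants of these two spaces by the characters
\[
\frac12\sum_{\alpha\in\Phi}\langle\alpha,\lambda\rangle\alpha,\qquad\sum_\chi\langle\chi,\lambda\rangle\chi ,
\]
where $\chi$ runs over the weights of $V$ with multiplicity. By the assumption on the trace form, the second is $2c$ times the first on $T\cap G^{\der}$. Hence, for a sufficiently divisible $b>0$, there is an isomorphism
\[
\iota\colon(\det\cQ)^{\otimes b/2c}\xrightarrow{\ \sim\ }\cO(-bK_{X_\mu})
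\]
over $\Ft$. It is $G$-equivariant up to a character, which takes unit values on $G_x$.

The two bundles are quotients of the constant bundles with fibers $V$ and $\fg$. So $\nu$ and $\nu_x$ induce $G_x$-invariant norms on the fibers of the two sides. Since $G_x$ is transitive on $X_\mu(\Fb)$, the isomorphism $\iota$ shifts these norms by one and the same constant at all points.

\emph{Step 2: reduction to volumes.} The smooth locus of $\widetilde M$ over $O_{\Ft}$ has a complement of codimension at least two. On this locus, $\iota$ identifies $-bK_{\widetilde M}$ with $\frac b{2c}\cN_\nu-\sum a_\lambda S_\lambda$ for some integers $a_\lambda$. By (M2), the section $e_\lambda$ lies in the smooth locus and meets no component other than $S_\lambda$. Pulling back along it and using Step 1, we obtain
\begin{equation}\label{alam}
\frac{a_\lambda}{b\,[\Ft:F]}=\vol_{\nu_x}(e_\lambda^*T_{\widetilde M})-\frac1{2c}\int_0^1\vol_\nu(V_r^{\Sigma_\lambda})\,dr+C,
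\end{equation}
where $C$ is independent of $\lambda$. The divisor $\sum S_\lambda$ is principal. So it suffices to show that the right-hand side is $\langle\delta(x),\lambda\rangle$ up to a constant independent of $\lambda$. Note that $Q_V(\Sigma_\lambda)$ and $Q_\fg(\Sigma_\lambda)$ are independent of $\lambda$, since $W_0$ commutes with $\Gamma$ and preserves the multiplicities of weights.

\emph{Step 3: the integral.} In Lemma \ref{volu} for $U=V$, the function $r\mapsto r_j-r$ has period $1/n_j$ and mean $1/2n_j$. Hence $\int_0^1(r_j-1/2n_j)\,dr=1/2$. The integral in \eqref{alam} is therefore $\frac12\operatorname{rank}\cQ+Q_V(\Sigma_\lambda)$, which is independent of $\lambda$.

\emph{Step 4: the tangent lattice.} A product of affine root groups maps isomorphically onto the open cell of $S_\lambda$. Hence the orbit map of $\cI_k$ at $t_\lambda$ is surjective on tangent spaces. By Nakayama's lemma, $e_\lambda^*T_{\widetilde M}$ is the image of $\Lie\cI\otimes O_{\Ft}$ in $\fg^{\Sigma_\lambda}$. We apply Lemma \ref{volu} to $(\fg,\nu_x)$ and $r=0$. Using $s_{-\alpha,\fa}=-s_{\alpha,\fa}$ and $\langle\alpha,\lambda\rangle\in\{0,\pm1\}$, we get
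\[
\vol_{\nu_x}(e_\lambda^*T_{\widetilde M})-Q_\fg(\Sigma_\lambda)
=\sum_{\langle\alpha,\lambda\rangle=1}s_{\alpha,\fa}(x)
=\frac12\sum_{\alpha\in\Phi}s_{\alpha,\fa}(x)\langle\alpha,\lambda\rangle
=\langle\delta(x),\lambda\rangle .\qedhere
\]
\end{proof}

\begin{cor}\label{qcar}\leavevmode
\begin{enumerate}
\item The divisor $K_M$ is $\Q$-Cartier. For every $G_{x_0}$-invariant norm $\nu$ on $V$, we have $-K_M\sim_\Q\frac1{2c}\cN_\nu$.
\item For every $\chi\in(\Q\Phi)^\Gamma$, the divisor $D_\chi=\sum_\lambda\langle\chi,\lambda\rangle S_\lambda$ on $M$ is $\Q$-Cartier.
\end{enumerate}
\end{cor}

\begin{proof}
Both assertions can be checked after the finite flat base change $\widetilde M\to M$. By Proposition \ref{intr} and Lemma \ref{exno}, we may apply Proposition \ref{cano} to $x=x_0$. This gives (i). Then Proposition \ref{cano} shows that $D_{\delta(x)}$ is $\Q$-Cartier for all rational $x\in\fa$. By Proposition \ref{intr} again, these $\delta(x)$ fill a neighborhood of $0$ in $(\Q\Phi)^\Gamma$. This gives (ii).
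\end{proof}

\subsection{The special fiber}

\begin{lem}\label{node}
Every point of codimension one of $M_k$ is a regular point or a node.
\end{lem}

\begin{proof}
If the point lies on only one component, then it is regular by (M3). Otherwise, it is the generic point of the Schubert variety of an element $w$ of length $\dim M_k-1$. If it lies on $S_\lambda$, then $t_\lambda$ covers $w$ in the Bruhat order. Hence $t_\lambda=ws$ for an affine reflection $s$.

The linear part of $s$ is determined by $w$. So the vectors $\lambda^\natural$ for all such $\lambda$ lie on one affine line. As they also lie on a sphere, there are at most two of them. The two components are regular at the point. Their scheme-theoretic intersection is Frobenius split by (M3), and hence reduced. Therefore the point is a node.
\end{proof}

\begin{lem}\label{freg}
Let $S$ be a component of $M_k$, and $\partial S$ the reduced complement of its open cell. Then $(S,t\,\partial S)$ is strongly $F$-regular for all rational $0\leq t<1$.
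\end{lem}

\begin{proof}
The open cell is an affine space, so $\partial S$ is a divisor. By (M3), for every $e\geq1$ there is a splitting $F^e_*\cO_S\to\cO_S$ which maps $F^e_*\cO_S(-\partial S)$ into $\cO_S(-\partial S)$. Twisting by $\partial S$, we see that
\[
\cO_S\to F^e_*\cO_S((p^e-1)\partial S)
\]
splits. For large $e$, we have $\lceil(p^e-1)t\rceil+1\leq p^e-1$.

By \cite[Theorem 3.9]{SS}, a pair $(S,\Delta)$ is globally $F$-regular if there is an effective divisor $C$ such that $\cO_S\to F^e_*\cO_S(\lceil(p^e-1)\Delta\rceil+C)$ splits for some $e$, and the pair is globally $F$-regular on $S\setminus C$. We apply this to $\Delta=t\,\partial S$ and $C=\partial S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lcst}]
The Cohen--Macaulay property is (M4). Condition (a) is Corollary \ref{qcar} (i), and (b) follows from (M3) and Lemma \ref{node}. Since $B_S\leq\partial S$, condition (c) follows from Lemma \ref{freg}.

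To prove (d) for $S=S_{\lambda_0}$, let $\chi\in(\Q\Phi)^\Gamma$ be the inner product with $\lambda_0^\natural$. The $\lambda^\natural$ are distinct points of a sphere centered at $0$. Hence $\langle\chi,\lambda\rangle<\langle\chi,\lambda_0\rangle$ for $\lambda\neq\lambda_0$. By Corollary \ref{qcar} (ii), we can take for $D_S$ a positive multiple of $\langle\chi,\lambda_0\rangle M_k-D_\chi$.
\end{proof}

\begin{cor}\label{para}
The local model $M'$ for a parahoric subgroup containing $\cI(O_F)$ is locally stable if and only if $K_{M'}$ is $\Q$-Cartier.
\end{cor}

\begin{proof}
The condition is necessary by definition. Suppose that it holds, and fix any extension of $O_E$ as the base. The scheme $M'$ is a model with reduced special fiber by \cite{PZ}. By (M5), there is a projective birational morphism $f\colon M\to M'$. Write $K_M=f^*K_{M'}+D$ with $D$ exceptional. Since $-K_M$ is nef by Corollary \ref{qcar} (i), the negativity lemma gives $D\geq0$. Thus $f^*(K_{M'}+M'_k)\leq K_M+M_k$, and the assertion follows from Theorem \ref{lcst}.
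\end{proof}

\section{Stable models of PEL Shimura varieties}\label{glob}

We return to the PEL datum of the introduction. The group $G_F$ splits over a tame extension, and its derived group is simply connected. The geometric simple factors of $G^{\der}$ are conjugate under $\Gal(\overline\Q/\Q)$. So the trace form of $V$ is the same multiple of the Killing form on each of them. Thus the hypotheses of Section \ref{lcrs} hold. We normalize $\mu$ so that $\cQ$ corresponds to the Lie algebra of an abelian variety.

\subsection{Rapoport--Zink integral models}\label{rzmd}

Choose the torus $A$ over $\Qp$ and the alcove $\fa$ stable under Frobenius. Then Frobenius preserves $\varphi_\fa$, and hence fixes $x_0$.

\begin{lem}\label{chai}
There is a self-dual $G_{x_0}$-invariant norm $\nu$ on $V_{\Qp}$ whose lattices $V_r$ generate a self-dual multichain $\cL$ of $O_B$-lattices in the sense of \cite[Chapter 3]{RZ}.
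\end{lem}

\begin{proof}
Let $z$ be the vertex defined by $O_B$ in the reduced building of $B_{\Qp}^\times$, and put $H=B^\times\times G$. Let $F'/\Qp$ be a finite tame Galois extension splitting $H$. Then $V_{F'}$ is the direct sum of pairwise non-isomorphic irreducible minuscule representations of $H$, indexed by $\Hom(L,F')$.

On each summand there is an $H_{(z,x_0)}$-invariant norm, as in Lemma \ref{exno}. It is unique up to an additive constant, because the weights have multiplicity one and form a single Weyl orbit. Hence the invariant norms on $V_{F'}$ form an affine space under $\Q^{\Hom(L,F')}$. The group $\Gal(F'/\Qp)$ acts affinely on this space. Since $*$ preserves $O_B$, duality with respect to $\psi$ defines an affine involution commuting with this action. Averaging gives a common fixed point, which descends to a norm $\nu$ on $V_{\Qp}$.

The lattices $V_r$ are stable under the units of $O_B\otimes\Z_p$, which span this ring. The normalizer of $O_B\otimes\Z_p$ fixes $z$. So it shifts $\nu$ by a constant on the summand of $V_{\Qp}$ belonging to each simple factor of $B_{\Qp}$. Therefore $\nu$ defines a chain of $O_B$-lattices in each such summand. We let $\cL$ be the product of these chains.
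\end{proof}

Let $\cG$ be the group scheme of similitudes of $\cL$, and put $K_p=\cG(\Z_p)$. The scheme $\cG$ is smooth by \cite[Theorem 3.16]{RZ}, and $\cG(O_F)=G(F)\cap G_{x_0}$. By Proposition \ref{intr}, the neutral component of $\cG_{O_F}$ is the Iwahori group scheme $\cI$. The group of components embeds in the torsion subgroup of $\pi_1(G)_\Gamma$. This is a $2$-group, and it is trivial if $L/L^+$ is unramified above $p$. In particular, $K_p/K_p^+$ has order prime to $p$.

Consider the moduli scheme of $\cL$-sets $(A_\Lambda)_{\Lambda\in\cL}$ of abelian schemes with $O_B$-action, polarization and $K^p$-level structure \cite[Definition 6.9]{RZ}. Let $\sS=\sS_K$ be the closure of $\Sh_K$ in it. The closure of $X_\mu$ in $\prod_{\Lambda}\Gr(\Lambda)$ is the local model $M$; see \cite[\S8.2]{PZ} and \cite[Proposition 2.3.7]{KP}. Hence \cite{RZ} and \cite[Theorem 2.2]{Pa00} give a diagram
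\begin{equation}\label{lmdg}
\sS\xleftarrow{\ \pi\ }\widetilde\sS\xrightarrow{\ q\ }M .
\end{equation}
Here $\pi$ is the $\cG$-torsor of trivializations of the polarized multichain $(H_1^{\mathrm{dR}}(A_\Lambda))$, the morphism $q$ is smooth and $\cG$-equivariant, and $q^*\cQ_\Lambda=\pi^*\Lie A_\Lambda$. In particular, $\sS$ is a model. Its complete local rings at the closed points of $\sS_k$ are isomorphic to complete local rings of $M$ \cite[Proposition 3.33]{RZ}.

\subsection{The Kodaira--Spencer map}

Put $\omega_r=(\det\Lie A_{V_r})^{-1}$.

\begin{prop}\label{ksiso}
The divisor $K_\sS$ is $\Q$-Cartier, and in $\Pic(\sS_k)\otimes\Q$ we have
\[
K_\sS|_{\sS_k}=\frac1{2c}\int_0^1\omega_r\,dr .
\]
\end{prop}

\begin{proof}
Over the smooth locus of $\sS$, the Gauss--Manin connection respects all the structures on $(H_1^{\mathrm{dR}}(A_\Lambda))$. So it defines a connection on the torsor $\pi$. Composing the horizontal lift with $dq$, we obtain an equivariant homomorphism $\pi^*T_\sS\to q^*T_M$. By the theorems of Serre--Tate and Grothendieck--Messing, it is injective on every fiber. Both bundles have rank $\dim X_\mu$, so it is an isomorphism.

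The non-smooth locus has codimension at least two. Hence there is an equivariant isomorphism $\pi^*\cO(bK_\sS)\cong q^*\cO(bK_M)$ for every $b$. In particular, $K_\sS$ is $\Q$-Cartier.

For sufficiently divisible $b$, Corollary \ref{qcar} (i) gives an isomorphism of line bundles between $bK_M$ and $-\frac b{2c}\cN_\nu$. Both sides are $\cG$-linearized. Since $M$ is proper and flat with geometrically connected and reduced fibers, the linearizations differ by a character $\theta$ of $\cG_{O_E}$. It remains to show that the line bundle on $\sS_k$ associated with $\theta$ and $\pi$ is torsion.

Let $\tau$ run over the factors of $L\otimes_\Q F$. Fix $\Lambda\in\cL$, and write $\Lambda\otimes O_F=\bigoplus_\tau\Lambda_\tau$. The characters $\det\Lambda_\tau$ span the space of $F$-rational characters of $G$ over $\Q$. The character $\theta$ and its $\Gamma$-average have the same restriction to $A$. Moreover, the special fiber of the closure of $A$ is a maximal torus of $\cI_k$. Therefore some positive power of $\theta$ agrees on $\cG_k$ with a monomial in the $\det\Lambda_\tau$.

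The line bundle associated with $\det\Lambda_\tau$ is $\det H_1^{\mathrm{dR}}(A_\Lambda)_\tau$. On $\sS_k$, the graded pieces of the conjugate filtration are the Frobenius pullbacks of those of the Hodge filtration. This gives
\[
\det H_1^{\mathrm{dR}}(A_\Lambda)_\tau\cong\bigl(\det H_1^{\mathrm{dR}}(A_\Lambda)_{\tau'}\bigr)^{\otimes p}
\]
for a permutation $\tau\mapsto\tau'$. Iterating, we see that these line bundles are torsion.
\end{proof}

\begin{rem}
In the Siegel case of genus $g$, we have $c=1/(2g+2)$ and $x_0=\frac1{2g+2}(g,g-1,\dots,1)$. If $A_0\to\dots\to A_g$ is the universal chain, then the right-hand side in Proposition \ref{ksiso} is the sum of the Hodge line bundles of $A_0,\dots,A_g$.
\end{rem}

\subsection{Stability of the integral models}

\begin{thm}\label{glst}\leavevmode
\begin{enumerate}
\item The scheme $\sS$ is locally stable, and $\sS_k$ is semi-log canonical.
\item The restriction of $K_\sS$ to $\sS_k$ is ample.
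\item If $\Sh_K$ is proper, then $\sS$ is stable.
\end{enumerate}
\end{thm}

\begin{proof}
(i): Apply Proposition \ref{crit} to $X=M$ and $X'=\sS$, using Theorem \ref{lcst} and \eqref{lmdg}.

(ii): Let $\Lambda_1,\dots,\Lambda_n$ be the lattices $V_r$ with $0<r\leq1$. By Proposition \ref{ksiso}, $K_\sS|_{\sS_k}$ is a combination of the Hodge line bundles of the $A_{\Lambda_i}$ in which every coefficient is positive.

After choosing a $K^p$-stable lattice away from $p$, we can represent each $A_{\Lambda_i}$ by an abelian scheme with a polarization of bounded degree. This defines a morphism from $\sS_k$ to a product of coarse Siegel moduli spaces. We claim that it is quasi-finite. Indeed, fix the polarized abelian varieties $A_{\Lambda_i}$. The isogenies between them and the images of generators of $O_B$ have prescribed norms for the positive definite Rosati forms, so there are finitely many choices for them. There are finitely many level structures, and the other members of the $\cL$-set are determined.

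The Hodge line bundle is ample on each Siegel moduli space. This is \cite[Theorem V.2.3]{FC} for principal polarizations, and the general case follows by Zarhin's trick. The pullback of an ample line bundle under a separated quasi-finite morphism is ample. This proves (ii).

(iii): If $\Sh_K$ is proper, then the abelian varieties which it parametrizes have potentially good reduction. This is Morita's conjecture; see \cite{MP}. Hence $\sS$ is proper by the valuative criterion. On a proper $O_E$-scheme, ampleness can be checked on the special fiber. So the assertion follows from (i) and (ii).
\end{proof}

Corollary \ref{mcor} follows from Theorem \ref{glst} (iii) and Lemma \ref{uniq}.

\begin{thm}\label{glg1}
Let $K_p^+\subset K'_p\subset K_p$, and let $E'/E$ be a finite extension of degree divisible by $[K_p:K_p^+]$. Then the normalization of $\sS\otimes O_{E'}$ in $\Sh_{K'_pK^p}\otimes E'$ is locally stable. It is stable if $\Sh_K$ is proper.
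\end{thm}

\begin{proof}
The cover $\Sh_{K'_pK^p}\to\Sh_K$ is a quotient of the torsor $\Sh_{K_p^+K^p}\to\Sh_K$, whose group $K_p/K_p^+$ has order prime to $p$. We conclude by Theorem \ref{glst} and Lemma \ref{tame}.
\end{proof}

\begin{thebibliography}{MSTWW}

\bibitem[AGLR]{AGLR} J.~Ansch\"utz, I.~Gleason, J.~Louren\c co, T.~Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[DR]{DR} P.~Deligne, M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, in: Lecture Notes in Math. 349, Springer, 1973.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Toroidal resolutions for some matrix singularities}, in: Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001.

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FHLR]{FHLR} N.~Fakhruddin, T.~Haines, J.~Louren\c co, T.~Richarz, \emph{Singularities of local models}, Math. Ann. 391 (2025).

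\bibitem[Ge]{Ge} A.~Genestier, \emph{Un mod\`ele semi-stable de la vari\'et\'e de Siegel de genre 3 avec structures de niveau de type $\Gamma_0(p)$}, Compositio Math. 123 (2000).

\bibitem[G\"o]{Go} U.~G\"ortz, \emph{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. 321 (2001).

\bibitem[HPR]{HPR} X.~He, G.~Pappas, M.~Rapoport, \emph{Good and semi-stable reductions of Shimura varieties}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[HRa]{HRa} T.~Haines, M.~Rapoport, \emph{Shimura varieties with $\Gamma_1(p)$-level via Hecke algebra isomorphisms: the Drinfeld case}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[HRi]{HRi} T.~Haines, T.~Richarz, \emph{Normality and Cohen--Macaulayness of parahoric local models}, J. Eur. Math. Soc. 25 (2023).

\bibitem[HW]{HW} N.~Hara, K.-i.~Watanabe, \emph{F-regular and F-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).

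\bibitem[Ko13]{Ko13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[Ko23]{Ko23} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge Tracts in Math. 231, 2023.

\bibitem[KP]{KP} M.~Kisin, G.~Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).

\bibitem[Ma]{Ma} G.~Marazza, \emph{On the geometry of integral models of Shimura varieties with $\Gamma_1(p)$-level structure}, arXiv:2509.21198.

\bibitem[Mi]{Mi} J.~S.~Milne, \emph{The points on a Shimura variety modulo a prime of good reduction}, in: The zeta functions of Picard modular surfaces, Univ. Montr\'eal, 1992.

\bibitem[MP]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[MS]{MS} L.~Ma, K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. 170 (2021).

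\bibitem[MSTWW]{MSTWW} L.~Ma, K.~Schwede, K.~Tucker, J.~Waldron, J.~Witaszek, \emph{An analogue of adjoint ideals and PLT singularities in mixed characteristic}, J. Algebraic Geom. 31 (2022).

\bibitem[Pa00]{Pa00} G.~Pappas, \emph{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. 9 (2000).

\bibitem[Pa18]{Pa18} G.~Pappas, \emph{Arithmetic models for Shimura varieties}, Proceedings of the ICM 2018, Vol. II.

\bibitem[Pa23]{Pa23} G.~Pappas, \emph{On integral models of Shimura varieties}, Math. Ann. 385 (2023).

\bibitem[PR08]{PR08} G.~Pappas, M.~Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008).

\bibitem[PR24]{PR24} G.~Pappas, M.~Rapoport, \emph{$p$-adic shtukas and Shimura varieties}, Camb. J. Math. 12 (2024).

\bibitem[PR26]{PR26} G.~Pappas, M.~Rapoport, \emph{Toric schemes and integral models for Shimura varieties with $\Gamma_1(p)$-type level}, arXiv:2602.23245.

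\bibitem[Pr]{Pr} G.~Prasad, \emph{Galois-fixed points in the Bruhat--Tits building of a reductive group}, Bull. Soc. Math. France 129 (2001).

\bibitem[PZ]{PZ} G.~Pappas, X.~Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).

\bibitem[Ra]{Ra} A.~Ramanathan, \emph{Equations defining Schubert varieties and Frobenius splitting of diagonals}, Publ. Math. IH\'ES 65 (1987).

\bibitem[RZ]{RZ} M.~Rapoport, Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton, 1996.

\bibitem[SS]{SS} K.~Schwede, K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
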